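\documentclass{article}
\usepackage{amsmath,amssymb}
\begin{document}
\def\C{{\cal C}}\def\T{{\cal T}}\def\H{{\cal H}}\def\P{{\cal P}}\def\R{{\cal R}}
\def\ov{\overline}\def\id{{\rm id}}\def\Hilb{{\rm Hilb}}
\def\la{\langle}\def\ra{\rangle}
\def\st#1{\medskip\noindent{\bf #1}\ }
\def\pf{\smallskip\noindent{\bf Proof.}\ }

\title{Embeddings of the Representation Categories of\\ Quantum $PSU(n)$ and Hyperfinite Subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\geq2$ and $q>1$, the representation category of $PSU_q(n)$ has a dimension preserving embedding into Hilbert spaces if and only if $q^2+q^{-2}$ is an integer. When $n\geq3$ and this integer is at least $4$, the category also embeds fully into the bimodules over the hyperfinite II$_1$ factor. There is then an irreducible hyperfinite subfactor whose standard invariant is that of $SU_q(n)$, and so has property (T). The construction starts from the pentagon equation for finite quantum dilogarithms. Fullness is deduced from an analogue of the normal subgroup theorem.
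\end{abstract}

\section{Introduction}

Doplicher, Pinzari and Roberts \cite{DPR} set out from the problem of embedding a tensor $C^*$--category into Hilbert spaces. For categories with conjugates, two sharper forms of the problem have become central. The first asks for an embedding preserving the intrinsic dimension of \cite{LR}. By Woronowicz's duality theorem \cite{W}, this amounts to a compact quantum group of Kac type with the given representation category. The second replaces Hilbert spaces by bimodules over the hyperfinite II$_1$ factor and asks that the embedding be full. Popa's reconstruction theorem \cite{P} provides full embeddings over factors which, in the non--amenable case, are not hyperfinite.

The test case for both problems is the representation category of $SU_q(n)$, or of its adjoint form $PSU_q(n)$. For $n\geq3$ and $q\neq1$ these have property (T) \cite{A,PV}. Vaes and Valvekens \cite{VV} singled out the existence of dimension preserving embeddings in type $A$ as an open problem. For $n=2$ the free orthogonal and quantum permutation groups provide them. In higher rank there is an isolated example of type $B_2$, coming from the Higman--Sims graph \cite{Ku}, and there are fibre functors of type $A$ in positive characteristic \cite{J}. The hyperfinite subfactors with property (T) standard invariant known to us are built from groups, as in \cite{BP}.

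We settle the first problem for $PSU_q(n)$ in all ranks. Thm.~4.2 says that such an embedding exists exactly when $t=q^2+q^{-2}$ is an integer. Our main result, Thm.~6.3, solves the second problem for all $n\geq3$ and all integers $t\geq4$. It yields an irreducible hyperfinite subfactor of index $[n]_q^2$ whose standard invariant is that of the fundamental representation of $SU_q(n)$. For $n=3$ every square $25,36,49,\dots$ occurs as such an index. Along the way we obtain discrete quantum groups with property (T), with the fusion rules of $PSU(n)$, and with an inner faithful finite dimensional representation.

The construction rests on one recent input, quoted as Thm.~2.3: the existence of unimodular finite quantum dilogarithms \cite{RW,SU,GRW}. We do not reprove it. We do not decide when $SU_q(n)$ itself has a dimension preserving embedding, and Thm.~6.3 leaves out $t=3$.

The paper is organized as follows. Section 2 fixes notation and states the quoted theorems. In Section 3 the pentagon equation is turned into a Hecke operator, together with unitaries that transport it along a shift. The quadratic relation found there is a form of the twisted convolution identity of \cite{AFK,RW}. Section 4 constructs the embeddings. Section 5, which is independent of the dilogarithm, shows that a dimension preserving tensor functor is either full or has finite image. Its proof follows the strategy of Margulis \cite{M}. In Section 6 a Galois automorphism excludes the finite alternative.

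Tensor $C^*$--categories will have direct sums and subobjects, and tensor functors will be unitary. As in \cite{DPR}, $(Y,Z)$ denotes the arrows from $Y$ to $Z$, and $\times$ is the tensor product of arrows. A tensor functor cannot increase the intrinsic dimension $d(Y)$. If it preserves $d(Y)$, it preserves the standard solutions of the conjugate equations for $Y$ and the dimensions of the subobjects of $Y$.

Given an object $K$ of $\T$, let $\T^K$ be the category of pairs $(Y,c)$ with $c\in(KY,YK)$ unitary. An arrow from $(Y,c)$ to $(Y',c')$ is a $T\in(Y,Y')$ with $T\times1\circ c=c'\circ1\times T$. We call such a $T$ {\it flat}. With the product $(YY',\,1\times c'\circ c\times1)$, this is a tensor $C^*$--category, and $(Y,c)$ is invertible whenever $Y$ is. The same construction underlies the representation category of a multiplicative unitary, and flatness is the condition of \cite[Lemma 3.2]{DPR}.

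\section{Preliminaries on Quantum Groups and Dilogarithms}

Fix $n\geq2$ and $q>1$, and put
$$t=q^2+q^{-2},\qquad d=[n]_q=\frac{q^n-q^{-n}}{q-q^{-1}}.$$
Let $\C$ be the representation category of $U_q(n)$. It is ${\mathbb Z}$--graded, with the fundamental representation $X={\mathbb C}^n$ in degree one. The part $\C_0$ of degree zero is the representation category of $PSU_q(n)$. In the weight basis of $X$, the self--adjoint arrow $R\in(X^2,X^2)$ is given, for $i<j$, by
$$R\,\xi_i\xi_i=q\,\xi_i\xi_i,\qquad R\,\xi_j\xi_i=\xi_i\xi_j,\qquad R\,\xi_i\xi_j=\xi_j\xi_i+(q-q^{-1})\xi_i\xi_j.$$
The algebra $\H_k=(X^k,X^k)$ is generated by $R_1,\dots,R_{k-1}$. It is the quotient of the Hecke algebra by the radical of the Markov trace $\tau$ determined by
$$\tau(xR_k^{-1})=q^{-n}d^{-1}\tau(x),\qquad x\in\H_k.$$
This is the normalized categorical trace. The left trace on $X$ is the state $\omega$ with density $q^{n+1-2i}/d$, and the right trace has density $q^{2i-n-1}/d$. The antisymmetrizer $p\in\H_n$ has trace $d^{-n}$. Its range is the determinant $\delta$.

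\st{2.1 Lemma}{\sl Let $m=1$ or $n$, let $Y$ be an object of $\T$, and let $\pi_k:\H_{mk}\to(Y^k,Y^k)$ be unital $^*$--homomorphisms with $\pi_{k+l}(S\times T)=\pi_k(S)\times\pi_l(T)$. Suppose the image of $p$ projects onto an invertible object. Then the $\pi_k$ extend to a tensor functor $F$ on the objects of $\C$ of degree divisible by $m$. If every $\pi_k$ is onto, $F$ is full on $\C_0$.}

\pf There are no arrows between different powers of $X$, so the $\pi_k$ define $F$ on subobjects of sums of the $X^{mk}$. Every object in question is $Z\delta^{-j}$ with $Z$ of this kind. The quantum determinant is central. Hence the flips $\delta Z\to Z\delta$ are unitary arrows, natural and multiplicative in $Z$, and trivial for $Z=\delta$. Their images let us move powers of $F(\delta)$, and so of its inverse, past $F(Z)$. Put $F(Z\delta^{-j})=F(Z)F(\delta)^{-j}$ and define the tensor structure by these unitaries. Since tensoring by an invertible object is an equivalence, $F$ extends uniquely to arrows, and the last assertion follows.

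\medskip
The next result is due to Pimsner and Popa \cite{PP} for $n=2$ and to Sawin \cite{S} in general. It also expresses the fact that the Poisson boundary of $\C$ is the representation category of the maximal torus, cf.\ \cite{NY2}.

\st{2.2 Theorem}{\sl In $\bigotimes_1^\infty(M_n,\omega)$ the $R_j$ generate the von Neumann algebra of fixed points of the diagonal torus. In particular their relative commutant is ${\mathbb C}$.}

\medskip
Now let $t\geq3$ be an integer, so that $\varepsilon=q^2$ is a real quadratic unit. Let $O$ be the ring of integers of ${\mathbb Q}(\varepsilon)$, put $\Gamma=O/(\varepsilon^n-1)O$, and let $\sigma$ be multiplication by $\varepsilon$ on $\Gamma$. With $s=q^{-n}-q^n$ we have $|\Gamma|=s^2$. A quadratic form on $\Gamma$ is an even ${\mathbb T}$--valued function $Q$ such that $\la x,y\ra=Q(x+y)Q(x)^{-1}Q(y)^{-1}$ is a bicharacter.

\st{2.3 Theorem}{\sl There are a $\sigma$--invariant non--degenerate quadratic form $Q$ and a $\sigma$--invariant function $E$ on $\Gamma$ such that $E(0)=q^{-n}$,
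$$|E(x)|=1,\qquad E(x)E(-x)=Q(x),\qquad x\neq0,$$
and, for $(h,y)\neq(0,0)$,
$$\sum_{x\in\Gamma}\la x,y\ra E(x+h)\ov{E(x)}=s\,E(h)E(y)\ov{E(h+y)}.\eqno(2.1)$$}

We have written the result in a normalization close to that of Izumi's equations for near--group categories \cite{I}. Up to sign, $E$ is a Galois conjugate of the finite quantum dilogarithm attached to the matrix of $\varepsilon^n$ on $O$. The reflection formula, the pentagon equation (2.1) and the algebraicity of the values are due to Radchenko and Wheeler \cite{RW}. Invariance under $\sigma$ is the conjugation invariance of the Shintani--Faddeev cocycle, whose values are expressed by Stark units in \cite{Ko}. That the conjugates at the second real place are unimodular follows from Stark's conjecture for real quadratic fields, for which we rely on \cite{SU}. They are the unitary Galois conjugates used in \cite{GRW}.

Note that $E(-x)=Q(x)\ov{E(x)}$ for all $x$, including $x=0$.

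\section{Shifts and Yang--Baxter Operators}

Let $t\geq3$ be an integer. Put $Z=\ker(1-\sigma)$ and $G=(1-\sigma)\Gamma$. Then
$$G=Z^\perp,\qquad |Z|=t-2,\qquad |G|=d^2,$$
and $1+\sigma+\dots+\sigma^{n-1}$ vanishes on $G$. The Wall form of $\sigma$ is the non--degenerate bicharacter on $G$ defined by $B(x,(1-\sigma)u)=\la x,u\ra$. Invariance of $Q$ gives
$$B(x,x)=Q(x),\qquad B(g,x)=B(x,-\sigma g),\qquad B(x,g)B(g,x)=\la x,g\ra.\eqno(3.1)$$
Let $a\in\Gamma$. Replace $y$ by $y+z$ in (2.1) and average over $z\in Z$ against $\la a,z\ra^{-1}$. Unless $h=0$ and $y\in Z$, this gives
$$\sum_{x\in a+G}\la x,y\ra E(x+h)\ov{E(x)}=\frac{s}{|Z|}E(h)\sum_{z\in Z}\la a,z\ra^{-1}E(y+z)\ov{E(h+y+z)}.\eqno(3.2)$$

Consider the twisted group algebra generated by unitaries $U_i(g)$, $g\in G$, $i\geq0$, with
$$U_i(x)U_i(y)=B(x,y)U_i(x+y),\qquad U_{i+1}(y)U_i(x)=B(x,y)U_i(x)U_{i+1}(y),$$
and with $U_i$, $U_j$ commuting when $|i-j|\geq2$. Thus $U_i(g)^*=Q(g)U_i(-g)$. The monomials $m=\prod_iU_i(w_i)$ are orthonormal for the canonical trace, again denoted by $\tau$. By (3.1),
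$$U_j(x)\,m=B\big(x,(1+\sigma)w_j-\sigma w_{j-1}-w_{j+1}\big)\,m\,U_j(x).\eqno(3.3)$$

Let $D_k$ be generated by $U_1,\dots,U_{k-1}$, let $\R$ be the weak closure of $\bigcup_kD_k$, and let $\rho$ be the shift $U_i\mapsto U_{i+1}$. A monomial whose last non--zero entry is $w_i$ does not commute with $U_{i+1}$. Hence $\R$ is a factor and $\rho^k(\R)'\cap\R=D_k$. The inclusion $\rho(\R)\subset\R$ has index $|G|$. So, as an $\R$--bimodule, $\rho$ is irreducible of dimension $d$, we have $(\rho^k,\rho^k)=D_k$ and $1\times y=\rho(y)$, and $\tau$ is the normalized categorical trace.

For $V\in D_2$ we write $V_i=\rho^{i-1}(V)$ and $\Lambda_k(V)=V_k\cdots V_1$. Define
$$W^a=d^{-1}\sum_{g\in G}E(a+g)U_1(g),\qquad S=W^0.$$

\st{3.1 Proposition}{\sl $S$ is self--adjoint and $S^2=1-(q-q^{-1})S$. If $a\notin G$, then $W^a$ is unitary. If $a=0$ or $a\notin G$, then $W=W^a$ satisfies
$$S_1W_2W_1=W_2W_1S_2.$$}

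\pf Self--adjointness follows from $E(-g)=Q(g)\ov{E(g)}$. Write $h=(1-\sigma)v$. The coefficient of $U_1(h)$ in $d^2WW^*$ is
$$\sum_{g\in G}\la g,\sigma v\ra E(a+g+h)\ov{E(a+g)}.$$
Suppose $h\neq0$ and apply (3.2) with $y=\sigma v$. Since $E(\sigma v+z)\ov{E(v+z)}=1$ for $z\in Z$, the coefficient is $sE(h)$ if $a=0$, and $0$ if $a\notin G$. For $h=0$ it is $d^2+sE(0)$ and $d^2$ respectively. As $s/d=q^{-1}-q$, the first two assertions follow.

Now let $g=(1-\sigma)u$ as well. Expanding and using (3.1), we find that the coefficients of $U_1(g)U_2(h)$ in $d^3S_1W_2W_1$ and in $d^3W_2W_1S_2$ are respectively
$$B(g,h)E(a+h)\sum_{x\in G}\la x,v-u\ra E(x+a+g)\ov{E(x)},$$
$$B(g,h)E(a+g)\sum_{x\in G}\la x,\sigma(v-u)\ra E(x+a+h)\ov{E(x)}.$$
They coincide if $a=g=h=0$. In all other cases (3.2) applies to both sums. They become $s|Z|^{-1}B(g,h)E(a+g)E(a+h)$ times
$$\sum_{z\in Z}E(v-u+z)\ov{E(a+v-\sigma u+z)}\quad\hbox{and}\quad\sum_{z\in Z}E(\sigma(v-u)+z)\ov{E(a+v-\sigma u+z)}.$$
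These agree because $E$ is $\sigma$--invariant and $\sigma z=z$.

\st{3.2 Corollary}{\sl The assignment $R_i^{-1}\mapsto S_i$ defines trace preserving inclusions $\H_k\subset D_k$, compatible with tensor products. If $a\notin G$ and $y\in\H_k$, then $y\Lambda_k(W^a)=\Lambda_k(W^a)\rho(y)$.}

\pf The case $a=0$ of the Proposition is the braid relation, so the $S_i$ give a $^*$--representation of the Hecke algebra. For $x\in D_k$ we have $\tau(xS_k)=q^{-n}d^{-1}\tau(x)$. Thus $\tau$ restricts to the Markov trace, and since $\tau$ is faithful the kernel is its radical. The last identity holds for $y=S_i$ by the Proposition.

\medskip
We shall compare $W^a$ with Gaussian operators, of the kind studied in \cite{GJ}. For a character $\chi$ of $G$, put $P^\chi=d^{-1}\sum_g\chi(g)Q(g)U_1(g)$, and write $P$ when $\chi=1$.

\st{3.3 Lemma}{\sl $P^\chi$ is unitary, and $y\Lambda_k(P^\chi)=\Lambda_k(P^\chi)\rho(y)$ for all $y\in D_k$. Moreover $\Lambda_k(P^\chi)\Lambda_k(P)^*$ is a product of operators $U_i(g)$, hence of finite order.}

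\pf The coefficient of $U_1(h)$ in $PP^*$ is $d^{-2}Q(h)\sum_gB(g,h)$, so $P$ is unitary. The coefficient of $U_1(x)U_2(y)$ in both $P_2P_1U_2(g)$ and $U_1(g)P_2P_1$ is
$$d^{-2}Q(x)Q(y)B(x,y)B(x,g)^{-1}B(g,y)^{-1}.$$
This proves the identity for $\chi=1$. The automorphism $U_i(g)\mapsto\chi(g)U_i(g)$ gives it in general.

By (3.1), $U_1(h)P=P^\chi$ for $\chi=B(\cdot,h)^{-1}$, and every $\chi$ has this form. Consequently, for each $h$ there is an $h'$ with $P_{i+1}U_i(h)=U_i(h)U_{i+1}(h')P_{i+1}$. The last assertion follows by induction on $k$.

\section{Embeddings Preserving the Dimension}

Although $d$ need not be an integer, blocks of $n$ generators act on a Hilbert space of dimension $d^n$.

\st{4.1 Lemma}{\sl There are a Hilbert space $H$ of dimension $d^n$ and trace preserving $^*$--homomorphisms $\pi_k:D_{nk}\to B(H^k)$ with
$$\pi_{k+l}(y\rho^{nk}(y'))=\pi_k(y)\otimes\pi_l(y').$$
There are unitaries $v(g)$ on $H$, $g\in G$, with $v(0)=1$, such that $\pi_k(D_{nk})$ is the commutant of the $v(g)^{\otimes k}$.}

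\pf By (3.3), a monomial commutes with $U_j$ if and only if
$$w_{j+1}-w_j=\sigma(w_j-w_{j-1}).$$
The solution with $w_{-1}=0$ and $w_0=g$ is $w_j=(1+\dots+\sigma^j)g$. It has period $n$, and $w_{n-1}=0$. Since $w_{nk}=g$, the algebra generated by $U_0,\dots,U_{nk-1}$ has trivial centre. It is therefore a full matrix algebra of size $d^{nk}$. For $k=1$ we write it as $B(H)$.

The monomial $r(g)=U_0(w_0)\cdots U_{n-2}(w_{n-2})$ commutes with $U_0,\dots,U_{n-2}$. As $w_{n-2}=-\sigma^{-1}g$, it satisfies $U_{n-1}(x)r(g)=B(x,g)r(g)U_{n-1}(x)$. The $r(g)$ commute with each other, so after rescaling they form a unitary representation of $G$.

On $H^k$, let $U_0$ act as $U_0$ on the first factor. For $0<i<n$, let $U_{jn+i}$ act as $U_i$ on factor $j+1$. For $0<j<k$, let $U_{jn}(g)$ act as $r(-g)\otimes U_0(g)$ on factors $j$ and $j+1$. The defining relations hold. Comparing dimensions, we obtain an isomorphism of the above matrix algebra onto $B(H^k)$, necessarily trace preserving. Its restriction to $D_{nk}$ is $\pi_k$.

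Put $v(g)=U_1(w_0)\cdots U_{n-1}(w_{n-2})$. Then $v(g)^{\otimes k}$ represents the monomial $\prod_{j=1}^{nk-1}U_j(w_{j-1})$. This commutes with $D_{nk}$, and conjugation by it multiplies $U_0(x)$ by $B(x,g)$. Since $B$ is non--degenerate, the last assertion follows.

\st{4.2 Theorem}{\sl Let $n\geq2$ and $q>1$. The representation category of $PSU_q(n)$ has an embedding $F$ into Hilbert spaces with $\dim F(Y)=d(Y)$ for all $Y$ if and only if $q^2+q^{-2}$ is an integer.}

\pf Suppose $t$ is an integer. Restrict $\pi_k$ to $\H_{nk}$. A projection $e\in\H_{nk}$ is sent to one of rank $d^{nk}\tau(e)$, which is the intrinsic dimension of its range. In particular $\pi_1(p)$ has rank one, and Lemma 2.1 gives the embedding.

Conversely, suppose all dimensions in $\C_0$ are integers. Among them are the elementary symmetric functions of the numbers $q^{2(i-j)}$, $1\leq i,j\leq n$. Indeed these are the dimensions of the objects having the weights of the exterior powers of ${\mathbb C}^n\otimes\ov{{\mathbb C}^n}$. So the $q^{2(i-j)}$ are the roots of a monic integral polynomial. The only roots of multiplicity $n-1$ are $q^2$ and $q^{-2}$. Hence $t$ is a rational algebraic integer.

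\section{A Dichotomy for Tensor Functors}

In this section $n\geq3$ and $q>1$ is arbitrary. Let $\T$ be a ${\mathbb Z}$--graded tensor $C^*$--category with irreducible unit. Let $F:\C\to\T$ be a tensor functor preserving degrees and intrinsic dimensions, such that every object of $\T$ is a subobject of some $F(Y)$. We omit $F$ from the notation and put $M_k=(X^k,X^k)_\T$.

\st{5.1 Theorem}{\sl Either $F$ is full, or $\T_0$ has only finitely many irreducible objects up to equivalence.}

\medskip
We use the Yetter--Drinfeld algebra associated with $F$ by Neshveyev and Yamashita \cite{NY}, with the order of tensor factors reversed. It is a unital $^*$--algebra $A$ with an ergodic action of $U_q(n)$ and a faithful invariant state $\varphi$. The multiplicity of an irreducible $Y$ in $A$ is $\dim(1,\ov Y)_\T$. Thus only degree zero occurs, and $F$ is full if and only if $A={\mathbb C}$.

The algebra $A$ carries equivariant unital $^*$--homomorphisms $\alpha_Y:A\to A\otimes B(Y)$. They are natural in $Y$ and satisfy $\alpha_{YZ}=(\alpha_Y\otimes\id)\alpha_Z$. The space $(Y,Z)_\T$ consists of the invariants in $A\otimes B(Y,Z)$, with
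$$T\times1=T\otimes1,\qquad 1_Y\times T=(\alpha_Y\otimes\id)(T).\eqno(5.1)$$

The map $\varphi\otimes\id$ projects $(Y,Z)_\T$ onto $(Y,Z)_\C$, orthogonally for the right trace. Since $F$ preserves standard solutions, the left and right traces agree on $\T$. Taking left partial traces of arrows of $\C$, we see that $\varphi\otimes\id$ commutes with $T\mapsto1_Y\times T$. This means that
$$(\varphi\otimes\id)\alpha_Y(x)=\varphi(x)1,\qquad x\in A.\eqno(5.2)$$
Hence $\alpha_Y$ extends normally to the weak closure $A''$ on $L^2(A,\varphi)$. Moreover the matrix entries $\alpha_{ij}$ of $\alpha_X$ act on $L^2(A,\varphi)$ as the generators of a $^*$--representation of the function algebra of $U_q(n)$.

Let ${\sf E}_r,{\sf F}_r,{\sf K}_r$ be the standard generators of the quantized enveloping algebra, acting on $A$. Let $\Xi$ be ${\sf E}_r$ or ${\sf F}_r$, and let $(\Xi_{ij})$ be its matrix on $X$. The equivariance of $\alpha_X$ reads
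$$\Xi\,\alpha_{ij}=\kappa_{ij}\,\alpha_{ij}\,\Xi+\sum_l\Xi_{il}\,\alpha_{lj}K'+\sum_l\Xi_{lj}\,\alpha_{il}K''.\eqno(5.3)$$
Here $K'$ and $K''$ are, in some order, non--zero multiples of $1$ and of ${\sf K}_r^{\pm1}$. For $r=n-1$ the scalar $\kappa_{nn}$ is $q$ or $q^{-1}$, and it is the same for ${\sf E}_r$ and ${\sf F}_r$. Only these features, which do not depend on conventions, will be used.

We begin with a version of Mautner's phenomenon.

\st{5.2 Lemma}{\sl The powers of $\alpha_{nn}$ tend weakly to zero on $L^2(A,\varphi)\ominus{\mathbb C}$.}

\pf Write $\alpha=\alpha_{nn}$, and let $\alpha'$ be $\alpha_{n,n-1}$ or $\alpha_{n-1,n}$. The fundamental representation is unitary, and so is its conjugate after a diagonal rescaling. Hence $\alpha$ is a contraction and, for some constant $C$,
$$\alpha'^*\alpha'\leq C(1-\alpha^*\alpha),\qquad \alpha'\alpha'^*\leq C(1-\alpha\alpha^*).$$
So $\alpha'\alpha^j\to0$ and $\alpha'^*\alpha^{*j}\to0$ strongly. It follows that $\alpha^i\alpha'\alpha^j\to0$ weakly as $i+j\to\infty$.

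The operator $\alpha$ commutes with the action of the Levi subgroup $L=U_q(n-1)\times U(1)$. For $r=n-1$, iterating (5.3) gives
$$\Xi\alpha^k=\kappa^k\alpha^k\Xi+\sum_{i+j=k-1}\kappa^i\alpha^i\alpha'\alpha^jK,$$
with $\kappa=\kappa_{nn}$ and $K$ a multiple of a power of ${\sf K}_r$. Let $z$ be a weak limit point of $(\alpha^k)$. Pair the identity with elements of $A$, first dividing by $\kappa^k$ if $\kappa>1$. We find that one of $z$, $z^*$ vanishes on ${\sf E}_rA+{\sf F}_rA$.

This operator commutes with $L$. In each isotypic component of $A$, the orthogonal complement of its kernel is therefore $L$--invariant and killed by ${\sf E}_r$ and ${\sf F}_r$. It is then a $U_q(n)$--module of degree zero on which a simple root acts trivially, so it consists of constants. As $z$ and $z^*$ fix $1$, the result follows.

\medskip
Put
$$\P(Y,Z)=\{T\in A''\otimes B(Y,Z):T\alpha_Y(x)=\alpha_Z(x)T,\ x\in A\}.$$
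These weakly closed spaces contain $(Y,Z)_\C$, and they form a tensor category under the operations (5.1). For $b\in\P(X,X)$ we write $\varphi(b)=(\varphi\otimes\id)(b)\in M_n$.

\st{5.3 Lemma}{\sl If $\T_0$ has infinitely many irreducibles, there is a $b\in\P(X,X)$ such that $\varphi(b)$ is diagonal and not scalar.}

\pf For irreducibles $U,V$ of $\T$, let $N_{UV}$ be the multiplicity of $V$ in $XU$. We claim that $\|N\|<d$ on $\ell^2({\rm Irr}\,\T)$. Tensoring by $\delta$ identifies degrees $j$ and $j+n$. So if the claim failed, fusion with $\ov XX$ would have $d^2$ in its spectrum on some $\ell^2({\rm Irr}\,\T_j)$.

Now $F$ induces a $^*$--homomorphism of tube algebras, so this representation of the fusion algebra of $\C_0$ is admissible \cite{PV,GhJ}. Since $\ov XX$ generates $\C_0$, it would have almost invariant vectors. Property (T) of $\C_0$ \cite{A,PV} would give a non--zero invariant vector. The fusion graph is connected, so by the Perron--Frobenius argument this vector is proportional to $U\mapsto d(U)$. Then $\T_j$ would be finite, and so would $\T_0$. This proves the claim.

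Let $z_V\in M_k$ be the central projection of $V$, and put $\mu_k(V)=\tau(z_V)$. The projections $z_V\circ1_X\times z_U$, with $z_U\in M_{k-1}$, form a partition of unity commuting with $1_X\times M_{k-1}$. For $k>n$, the states $\tau$ and $\tau(p\,\cdot)/\tau(p)$ give them the masses
$$\mu_{k-1}(U)\,\frac{N_{UV}\,d(V)}{d\cdot d(U)}\qquad\hbox{and}\qquad\mu_{k-n}(\delta^{-1}V)\,\frac{N_{UV}\,d(U)}{d\cdot d(V)}.$$
For the second, note that $p$ cuts $X^k$ down to $\delta X^{k-n}$. Note also that the partial trace of $p$ over its first factor is proportional to the antisymmetrizer on $n-1$ factors, whose range is $\ov X\delta$.

The sum of the geometric means of these masses is at most $\|N\|/d$. Let $\beta_k$ be the sum of the projections for which the first mass is the larger. Then
$$\tau(\beta_k)-\tau(p\beta_k)/\tau(p)\geq1-\|N\|/d>0.\eqno(5.4)$$

Regard $M_k$ as a subalgebra of $(A'',\varphi)\otimes\bigotimes_1^\infty(M_n,\omega)$. The product state restricts to $\tau$. Let $b$ be a weak limit point of the $\beta_k$. It commutes with $1_X\times M_l$ for every $l$, and in particular with $R_j$ for $j\geq2$. By Theorem 2.2, $b\in A''\otimes M_n$.

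By (5.1), $b$ commutes with $\alpha_X(x)$ whenever $x$ is a matrix entry of an element of some $M_l$. These entries span $A$, since each irreducible of degree zero occurs in some $X^l\ov X^l$. So $b\in\P(X,X)$. The matrix $\varphi(b)$ is diagonal because $(\varphi\otimes\id)(\beta_k)\in\H_k$ commutes with the torus. It is not scalar, by (5.4).

\medskip
The rank enters through the next lemma. We move $b$ to infinity along a wall of the Weyl chamber. This erases its dependence on $A''$ but retains part of $\varphi(b)$.

\st{5.4 Lemma}{\sl Let $b\in\P(X,X)$, and suppose $\varphi(b)$ is diagonal and not in the span of $1$ and $e_{nn}$. Then $\P(X,X)$ contains a non--scalar diagonal matrix with entries in ${\mathbb C}$.}

\pf Let $Y_k\subset X^k$ be the $k$th symmetric power. It has an orthonormal weight basis $\eta_m$, indexed by $m\in{\mathbb N}_0^n$ with $\sum m_i=k$. The vector $\eta_m$ is proportional to $\sum_wq^{-{\rm inv}(w)}\xi_w$, summed over the words $w$ with $m_i$ letters $i$.

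The normalized right trace $\omega_k$ on $Y_k$ gives $\eta_m$ a weight proportional to $\prod_{i<n}q^{-2(n-i)m_i}$. Thus the distribution of $m'=(m_1,\dots,m_{n-1})$ converges, as $k\to\infty$, to a product of geometric distributions.

The arrow $c_k=R_k^{-1}\cdots R_1^{-1}$ maps $XY_k$ onto $Y_kX$. There $c_k^*c_k$ has the eigenvalues $q^{-2k}$ and $q^2$. Hence
$$\Psi_k(x)=(\id\otimes\id\otimes\omega_k)\big(c_k^*\,(\alpha_{Y_k}\otimes\id)(x)\,c_k\big),\qquad x\in A''\otimes M_n,$$
defines maps of norm at most $q^2$. They are composed of categorical operations, so they preserve $\P(X,X)$.

We first show that $\Psi_k(x)\to0$ weakly when $\varphi(x)=0$. By the convergence of the distributions, we may replace $\omega_k$ by the vector state of $\eta_m$, with $m'$ fixed. Since $c_k$ preserves weights, each entry of $\Psi_k(x)$ is then a sum of boundedly many terms. Each term is a bounded scalar times a matrix coefficient of $\alpha_{Y_k}$ applied to an entry of $x$. The coefficient is taken between basis vectors whose indices $m'$ do not depend on $k$.

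The formula for $\eta_m$ shows that such a basis vector is close to $\eta\otimes\xi_n^{\otimes(k-l)}$, where $\eta$ is the basis vector of $Y_l$ with the same $m'$. The error tends to zero as $l\to\infty$, uniformly in $k$. So the coefficient is close in norm, on $L^2(A,\varphi)$, to a fixed coefficient of $\alpha_{Y_l}$ times $\alpha_{nn}^{k-l}$. The assertion now follows from Lemma 5.2.

Next, $\Psi_k$ preserves the diagonal matrices with scalar entries. Pass to a subsequence along which it converges on them to a map $\Psi$. Then $\Psi_k(b)\to\Psi(\varphi(b))$ weakly, so $\Psi(\varphi(b))\in\P(X,X)$.

The formula for $R$ shows that the letter carried to the right by $c_k$ never increases. When it stays equal to $i$, it acquires the factor $q^{-m_i}$. Therefore the $i$th entry of $\Psi_k(e_{ll})$ vanishes for $l>i$, and for $l=i$ it is the mean of $q^{-2m_i}$ under $\omega_k$. This mean has a positive limit for $i<n$, and tends to zero for $i=n$. So $\Psi$ is triangular, with kernel ${\mathbb C}e_{nn}$.

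Finally $\Psi(1)$ is a non--zero scalar, since $\Psi_k(1)\in(X,X)_\C$. Thus $\Psi(\varphi(b))$ is scalar only if $\varphi(b)$ lies in the span of $1$ and $e_{nn}$.

\medskip
\noindent{\bf Proof of Theorem 5.1.} Suppose $\T_0$ is infinite, and take $b$ as in Lemma 5.3. By (5.2), transposing with the conjugates of $\C$ gives a bijection of $\P(X,X)$ onto $\P(\ov X,\ov X)$ commuting with $\varphi$. It sends $e_{11}$ to the projection onto the lowest weight of $\ov X$. The diagram automorphism of $U_q(n)$ exchanges $X$ and $\ov X$, so Lemma 5.4 also holds with $e_{11}$ in place of $e_{nn}$.

Since $n\geq3$, the non--scalar matrix $\varphi(b)$ cannot lie in the span of $1,e_{11}$ and also in that of $1,e_{nn}$. Hence $\P(X,X)$ contains a non--scalar matrix ${\rm diag}(b_1,\dots,b_n)$ with $b_i\in{\mathbb C}$. This says that $\alpha_{ij}=0$ whenever $b_i\neq b_j$.

Choose $r$ with $b_r\neq b_{r+1}$, so that $\alpha_{r,r+1}=\alpha_{r+1,r}=0$. For $j\neq r,r+1$, one of $\alpha_{rj}$ and $\alpha_{r+1,j}$ vanishes, and then (5.3) shows that both do. The same holds for columns. So $\alpha_{rr}$ and $\alpha_{r+1,r+1}$ are unitary.

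Applying (5.3) to $\alpha_{r,r+1}=0$ gives $\alpha_{r+1,r+1}K'+\alpha_{rr}K''=0$. Thus ${\sf K}_r$ is a multiple of a unitary. It is positive and fixes $1$, so ${\sf K}_r=1$ on $A$. By Weyl group symmetry all weights of $A$ are zero. Hence $A={\mathbb C}$ and $F$ is full.

\section{Flat Intertwiners and Hyperfinite Subfactors}

From now on $n\geq3$ and $t\geq4$ is an integer, so that $G\neq\Gamma$. For $a\notin G$ put
$$M_k^a=\{y\in D_k:\ y\Lambda_k(W^a)=\Lambda_k(W^a)\rho(y)\}.$$
By Corollary 3.2, $\H_k\subset M_k^a$.

\st{6.1 Theorem}{\sl There is an $a\notin G$ such that $M_k^a=\H_k$ for all $k$.}

\pf Let ${\cal B}$ be the category of $\R$--bimodules of finite index. Then $M_k^a$ is the endomorphism algebra of the $k$th power of $(\rho,W^a)$ in ${\cal B}^\rho$. The range of $p$ has dimension $d^n\tau(p)=1$, so it is invertible. Lemma 2.1 gives a tensor functor $\C\to{\cal B}^\rho$. Let $\T^a$ be the category generated by its image, retaining only arrows between objects of equal degree. Since $d(\rho)=d(X)$, the functor $\C\to\T^a$ preserves dimensions. By Theorem 5.1 it suffices to find an $a$ for which $\T_0^a$ is infinite.

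Suppose that $\T^a_0$ is finite. We first show that
$$E(x)/E(x')\ \hbox{is cyclotomic for all}\ x,x'\in a+G.\eqno(6.1)$$
For a character $\chi$ of $G$, put $u_k=\Lambda_k(W^a)\Lambda_k(P^\chi)^*\in D_{k+1}$. By Lemma 3.3 it commutes with $M_k^a$. So $\theta_\chi(y)=d^k\tau(yu_k)$ is a trace on $M_k^a$. For $y\in M_k^a$ and $y'\in M_l^a$,
$$\tau\big(y\rho^k(y')u_{k+l}\big)=\tau\Big(\rho^k\big(\Lambda_l(P^\chi)^*y'\Lambda_l(W^a)\big)\,yu_k\Big)=\tau(y'u_l)\,\tau(yu_k),$$
since the two factors in the middle involve disjoint sets of generators. Thus $\theta_\chi$ is multiplicative for tensor products.

As $\delta\rho$ is irreducible, $pD_{n+1}p={\mathbb C}p$. Hence $u_np=\theta_\chi(p)p$ and $|\theta_\chi(p)|=1$. So $\theta_\chi$ extends to a character of the Grothendieck ring of $\T^a$, with
$$\theta_\chi(X)=d^{-1}\sum_{g\in G}E(a+g)\ov{\chi(g)Q(g)}.\eqno(6.2)$$
By the last part of Lemma 3.3, $\theta_\chi(\delta)/\theta_1(\delta)$ is a root of unity. Choose $\kappa$ with $\kappa^n\theta_1(\delta)=1$. The characters $Y\mapsto\kappa^{\deg Y}\theta_\chi(Y)$ then all send $\delta$ to a root of unity.

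A ${\mathbb Z}$--graded extension of a fusion category is determined by an element of its Brauer--Picard group, which is finite. For sufficiently divisible $m$ the obstructions of \cite{ENO2} vanish on ${\mathbb Z}/m$, so $\T^a$ is the pull--back of a ${\mathbb Z}/m$--graded fusion category. The Grothendieck ring of the latter is obtained by setting an invertible object $\iota$ of degree $m$ equal to $1$.

The object $\iota^n\delta^{-m}$ is invertible of degree zero, hence of finite order. So our characters send $\iota$ to roots of unity. After a further twist by a root of unity raised to the degree, each descends to the fusion category. Characters of the Grothendieck ring of a fusion category take cyclotomic values \cite[Thm.~8.51]{ENO1}. Thus $\kappa\theta_\chi(X)$ is cyclotomic for every $\chi$. Fourier inversion in (6.2) gives (6.1).

Now suppose that (6.1) holds for every $a\notin G$. Since $|G|>|Z|$, we may fix $h\in G\setminus Z$. For $y\in\{0,-h\}$, formula (3.2) reads
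$$J_a(y):=\sum_{x\in a+G}\la x,y\ra E(x+h)\ov{E(x)}=\frac s{|Z|}\sum_{z\in Z}\la a,z\ra^{-1}\psi_y(z),$$
where $\psi_y(z)=E(h)E(y+z)\ov{E(h+y+z)}$. We have $\psi_0(0)=q^{-n}$ and $\psi_{-h}(0)=Q(h)q^{-n}$, while $|\psi_y(z)|=1$ for $z\neq0$.

By (6.1), $J_a(y)$ is cyclotomic for $a\notin G$. As $a$ varies, $\la a,\cdot\ra$ runs through all non--trivial characters of $Z$. Hence every $\psi_y(z)-\psi_y(0)$ is cyclotomic. Since $2q=\sqrt{t+2}+\sqrt{t-2}$ is cyclotomic, so is every $\psi_y(z)$.

Let $\gamma$ be an automorphism of the maximal cyclotomic field with $\gamma(q^2)=q^{-2}$. It commutes with complex conjugation, and so preserves the unit circle. Also $|\gamma(s)|=|s|$ and $|\gamma(\psi_y(0))|=q^n>|s|$. Using $s^2=|Z|\,|G|$, we get, for any $a\notin G$ and both values of $y$,
$$|\gamma(J_a(y))|\geq\frac{|s|}{|Z|}(|s|-|Z|)=|G|\Big(1-\frac{\sqrt{t-2}}{d}\Big).$$
But $d\geq[3]_q=t+1$ and $(t+1)^2\geq12(t-2)$. So the right hand side is at least $|G|(1-1/\sqrt{12})>|G|/\sqrt2$.

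On the other hand, the two numbers $\gamma(J_a(y))$ are Fourier coefficients of the unimodular function $x\mapsto\gamma(E(x+h)\ov{E(x)})$ on $a+G$. They belong to distinct characters of $G$, because $h\notin Z=G^\perp$. By Bessel's inequality the sum of their squared moduli is at most $|G|^2$. This contradiction completes the proof.

\st{6.2 Theorem}{\sl There are a finite dimensional Hilbert space $K$ and a full tensor functor $Y\mapsto(F(Y),c_Y)$ from $\C_0$ to $\Hilb^K$ with $\dim F(Y)=d(Y)$. The space $K$ has a one dimensional summand on which every $c_Y$ is the flip.}

\pf Take $a$ as in Theorem 6.1 and put
$$C_m=\Lambda_m(W^a)\,\rho(\Lambda_m(P))\cdots\rho^{n-1}(\Lambda_m(P))\in D_{m+n}.$$
Since distant generators commute, $C_{m+l}=\rho^m(C_l)C_m$. By Lemma 3.3, an element $y\in D_m$ satisfies $yC_m=C_m\rho^n(y)$ if and only if $y\in M_m^a$.

Let $K=H\oplus\ell^2(G)$. Define $c:KH\to HK$ to be $\pi_2(C_n)$ on the summand $H$, and the flip followed by $v(g)$ on the line belonging to $g\in G$. On the $k$th power of $(H,c)$ the corresponding unitaries are $\pi_{k+1}(C_{nk})$ and $v(g)^{\otimes k}$. By Lemma 4.1 and Theorem 6.1, the flat operators on $H^k$ form the algebra $\pi_k(M_{nk}^a)=\pi_k(\H_{nk})$.

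Now apply Lemma 2.1. Dimensions are preserved as in Theorem 4.2. The line belonging to $g=0$ is the required summand.

\medskip
Let $\mathbb G$ be the compact quantum group defined by $F$. It is of Kac type, so its dual has property (T), see \cite{A,VV}. The $c_Y$ define a $^*$--representation of its Hopf $^*$--algebra on $K$. Fullness says precisely that this representation is inner faithful in the sense of \cite{BB}.

The passage to the hyperfinite factor is by an infinite product action, as in \cite{B,V}. We include the argument.

\st{6.3 Theorem}{\sl Let $n\geq3$ and let $q^2+q^{-2}$ be an integer $\geq4$. Then the representation category of $PSU_q(n)$ is equivalent to a full tensor subcategory of the bimodules over the hyperfinite {\rm II}$_1$ factor. There is an irreducible hyperfinite subfactor of index $[n]_q^2$ whose standard invariant is that of the fundamental representation of $SU_q(n)$.}

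\pf Let ${\cal N}=\bigotimes_1^\infty B(K)$, with its trace $\tau$. Let $L_Y\in B(F(Y)\otimes K)$ be $c_Y$ composed with the flip. Write $L_Y^{(j)}=L_{Y,1}\cdots L_{Y,j}$, where the second index labels the copy of $K$. The formula
$$\lambda_Y(x)=\lim_jL_Y^{(j)}(1\otimes x)L_Y^{(j)*}$$
defines a trace preserving homomorphism ${\cal N}\to B(F(Y))\otimes{\cal N}$, and so an ${\cal N}$--bimodule. It is natural in $Y$, and $\lambda_{YZ}=(\id\otimes\lambda_Z)\lambda_Y$. We thus have a tensor functor from $\C_0$ to ${\cal N}$--bimodules.

Let ${\cal I}$ be the space of $T\in B(F(Y),F(Z))\otimes{\cal N}$ intertwining $\lambda_Y$ with $\lambda_Z$. It is finite dimensional, since these bimodules have conjugates. For $T\in{\cal I}$, the operator $L_{Z,1}^*TL_{Y,1}$ commutes with the first copy of $B(K)$. It is therefore the shift of an element $\Theta(T)\in{\cal I}$. The map $\Theta$ is unitary for the $2$--norm.

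The expectation of $T$ onto the first $j$ copies of $B(K)$ is
$$L_Z^{(j)}\,(\id\otimes\tau)(\Theta^jT)\,L_Y^{(j)*}.$$
Hence $\|(\id\otimes\tau)(\Theta^jT)\|_2\to\|T\|_2$. Letting $j\to\infty$ along a sequence with $\Theta^j\to1$, we see that $T\in B(F(Y),F(Z))\otimes1$.

Now $TL_Y=L_Z\Theta(T)$. Restricting to the distinguished line in $K$ gives $\Theta(T)=T$. So $T$ is flat, and by Theorem 6.2 it comes from an arrow of $\C_0$. The functor is therefore full.

Finally, $X\ov X$ is an irreducible $Q$--system in $\C_0$ of dimension $d^2$. Its image defines an irreducible inclusion ${\cal N}\subset{\cal M}$ of index $d^2$ \cite{LR}, and ${\cal M}$ is hyperfinite because the index is finite. By fullness, the higher relative commutants are the endomorphism algebras of the alternating products of $X$ and $\ov X$. This is the standard invariant of the fundamental representation of $SU_q(n)$.

\end{document}
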